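\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Def}[equation]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\bd}{\partial}
\newcommand{\dL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\title[Stable non-uniqueness of Ricci flow]{Stable non-uniqueness of Ricci flow through singularities\\ on every closed four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed four-manifold carries a nonempty open set of Riemannian metrics whose Ricci flows can be continued past the first singular time in several ways. The continuations are smooth Ricci flows on closed manifolds of different topological types. No symmetry is imposed on the initial metrics. As a corollary, four-dimensional Ricci flow through singularities is not unique even for generic initial data, in contrast with three-dimensional Ricci flow and with the mean curvature flow of hypersurfaces. The singularity is a neckpinch with cross-section $S^3/Q_8$. We resolve it by gluing in a quotient of Appleton's steady soliton, whose strict linear stability was recently proved by Law.
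\end{abstract}

\maketitle

\section{\bf Introduction}

We consider a Ricci flow $\bd_tg=-2\Ric$ on a closed manifold $M$ that becomes singular at a finite time $T$. A basic question, for this and other geometric flows, is whether the smooth initial data determine what happens after time $T$.

For mean curvature flow the question goes back to Evans--Spruck \cite{ES}, and the answer is negative. Lee--Zhao \cite{LZ} realized every asymptotically conical self-shrinker as a singularity of a closed embedded flow, and deduced that level set flows of smooth closed hypersurfaces of dimensions $3$ to $6$ can fatten. Ilmanen--White \cite{IW} gave examples of surfaces, and further singularity models were realized in \cite{CLSZ}. However, fattening is exceptional. The flows of disjoint hypersurfaces stay disjoint, so at most countably many members of a family of parallel hypersurfaces fatten; see \cite{Il}.

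For Ricci flow in dimension three, Kleiner--Lott \cite{KL} constructed a flow through singularities and Bamler--Kleiner \cite{BK22} proved that it is unique. Beginning in dimension five, Angenent--Knopf \cite{AK22} found asymptotically conical shrinkers with several forward evolutions, and by Stolarski's theorem \cite{Sto} these shrinkers model singularities of closed flows. In dimension four, Haslhofer \cite{Has} conjectured that some flow on $S^1\times S^3/\ZZ_k$, $k\ge3$, forms a quotient neck and then continues in two ways, modeled on an orbifold quotient of the Bryant soliton and on Appleton's soliton \cite{App}. These statements concern specially chosen initial metrics. They leave room for the hope that, as in mean curvature flow, a small perturbation of the initial data restores uniqueness.

In this paper we show that this hope fails on every closed four-manifold. We use a restrictive notion of continuation, so that the result does not depend on a definition of weak solutions. Let $\Omega\subset M$ be the set of points near which the curvature stays bounded as $t\nearrow T$, and let $g(T)$ be the limit metric on $\Omega$.

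\begin{Def}\label{def:cont}
A \emph{smooth continuation} of the flow on a closed, possibly disconnected, manifold $X$ is a smooth Ricci flow $g^+(t)$, $t\in(T,T']$, on $X$, together with an open embedding $\Omega\subset X$, such that the following hold.
\begin{enumerate}
\item $g^+(t)\to g(T)$ in $C^\infty_{\rm loc}(\Omega)$ as $t\searrow T$.
\item For each $\delta>0$ there is a compact set $\Omega'\subset\Omega$ such that, for all $t$ close to $T$, the set $X\setminus\Omega'$ has volume less than $\delta$, its components have diameter less than $\delta$, and its scalar curvature is greater than $1/\delta$.
\item The metrics $g^+(t)$ are noncollapsed at scales below $1$ in Perelman's sense, uniformly in $t$.
\end{enumerate}
\end{Def}

Thus the two flows fit together into a Ricci flow spacetime in the sense of \cite{KL}. Its scalar curvature is bounded below, and no volume is created at time $T$. Let $Y$ be the $S^2$-bundle over $\RR P^2$ described in Section \ref{sec:cap}. Its fundamental group is $\ZZ_2$.

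\begin{Thm}\label{main}
Let $M$ be any closed connected smooth four-manifold. There is a nonempty set $\mathcal O$ of Riemannian metrics on $M$, open in the $C^\infty$ topology, with the following property. The Ricci flow starting from any metric in $\mathcal O$ develops a Type I neckpinch modeled on $\RR\times S^3/Q_8$ at its first singular time, and it has a smooth continuation on each of the manifolds
\[
M\sqcup S^4,\qquad M\sqcup Y,\qquad (M\#Y)\sqcup S^4,\qquad (M\#Y)\sqcup Y.
\]
\end{Thm}

\begin{Cor}\label{cor}
On a closed connected four-manifold, the metrics whose Ricci flow has at most one smooth continuation past the first singular time are never dense. On a nonempty open set of metrics, at least three different homotopy types occur immediately after that time.
\end{Cor}

Any theory of a canonical four-dimensional Ricci flow, even one restricted to generic metrics, must therefore contain a selection rule that discards some smooth continuations. We do not discuss which rule is appropriate. We also make no claim of openness in dimensions above four.

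We briefly describe the strategy. The idea of using quotient necks and Appleton's soliton as a source of non-uniqueness is Haslhofer's. We apply it to the quaternion group $Q_8$, for two reasons. First, $S^3/Q_8$ embeds in every four-manifold. Second, a free quotient of Appleton's soliton on $O(-4)$ fills $S^3/Q_8$ in three ways, one for each cyclic subgroup of order four. The proof then has two parts. We show that an open set of flows pinches such a neck and leaves two horns that are asymptotically round and have slowly varying slope. We then show that any such horn can be resolved by the soliton, in any of the three positions. Besides standard local estimates, the inputs are the existence of the soliton \cite{App} and its strict linear stability, proved in a recent preprint of Law \cite{Law}. Both are stated in Theorem \ref{thm:AL}.

The main difficulty is the absence of symmetry. Conical singularities can be treated by restricting the data to a set of finite codimension, as in \cite{Sto,LZ}, but here every nearby initial metric must be allowed. Moreover, the cap emerges at a scale much smaller than $\sqrt{t-T}$, and errors made on the neck are amplified by the square of the ratio of the two scales before they reach the cap. We therefore need derivative estimates for the horn on lengths much longer than its radius, and an approximate solution that is accurate to second order.

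Several ingredients have antecedents. Neckpinches were constructed under symmetry assumptions in \cite{AK04,AK07,IKS}; see \cite{BL} for a general study of cylindrical Ricci flows. Our estimate for the asymmetric part of the metric is a simple relative of the symmetry improvement arguments in \cite{Br,BK21}. The matching of a steady soliton to a horn follows Angenent--Caputo--Knopf \cite{ACK}, who treated rotationally symmetric flows with Bryant caps. Carson \cite{Car} treated more general singular metrics. Weighting a perturbation by a power of the curvature larger than one is an idea from \cite{BK22}.

Section \ref{sec:pre} collects the facts about the soliton and the evolution equations that we need. The open set of neckpinches is constructed in Section \ref{sec:neck}, and the approximate continuations in Section \ref{sec:approx}. Section \ref{sec:barrier} contains a barrier and a Liouville theorem. In Section \ref{sec:proof} we correct the approximate flows and prove Theorem \ref{main} and Corollary \ref{cor}.

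\section{\bf Preliminary facts and evolution equations}\label{sec:pre}

\subsection{The cap}\label{sec:cap}

Regard $S^3$ as the group of unit quaternions, and let $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$ act on the right. Put $S=S^3/Q_8$, with its metric $g_S=\sigma_1^2+\sigma_2^2+\sigma_3^2$ of curvature $1$. Here $\sigma_1,\sigma_2,\sigma_3$ is the left-invariant coframe dual to $i,j,k$. Right multiplication by $\frac12(1+i+j+k)$ induces an isometry $\tau$ of $S$ of order three, which permutes the $\sigma_l^2$ cyclically.

For a symmetric $2$-tensor $h$ we write $\Rm(h)_{ab}=R_{acbd}h^{cd}$, with the sign for which $\Rm(g)=\Ric$, and $\Rm(h,h)=\langle\Rm(h),h\rangle$.

\begin{Thm}[Appleton \cite{App}; Law \cite{Law}]\label{thm:AL}
The line bundle $O(-4)$ over $S^2$ carries a complete noncollapsed steady soliton, $\Ric+\na^2f=0$, with positive scalar curvature. On the complement $(0,\infty)\times S^3/\langle i\rangle$ of the zero section it has the form
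\[
ds^2+a(s)^2\sigma_1^2+b(s)^2(\sigma_2^2+\sigma_3^2),\qquad f=f(s),
\]
where $b\to\infty$ and $a/b\to1$ as $s\to\infty$ \cite{App}. This soliton is strictly linearly stable \cite{Law}. That is,
\begin{equation}\label{stable}
\int\big(|\na h|^2-2\Rm(h,h)\big)e^{-f}\,dV>0
\end{equation}
for every nonzero symmetric $2$-tensor $h\in H^1(e^{-f}dV)$.
\end{Thm}

Right multiplication by $j$ is an isometric involution of the soliton. It is free, since it acts on the zero section as the antipodal map. Let $(N,g_N,f)$ be the quotient. It also satisfies \eqref{stable}. We scale it so that $R+|\na f|^2=1$. With $\Delta_f=\Delta-\na_{\na f}$ we then have $\Delta f=-R$ and $\Delta_ff=-1$. The function $\zeta=b^2$ is smooth, positive and proper on $N$.

\begin{Lem}\label{lem:asymp}
As $\zeta\to\infty$, we have $f\sim-\zeta/4$ and
\[
g_N=\frac{d\zeta^2}{4m_N(\zeta)}+\zeta g_S+O(e^{-c\zeta}),\qquad m_N=4+\frac8\zeta+O(\zeta^{-2}),\qquad \na f=\Big(-4+\frac8\zeta+O(\zeta^{-2})\Big)\bd_\zeta .
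\]
These expansions may be differentiated any number of times. In particular $R\ge c/\zeta$ on $N$.
\end{Lem}

\begin{proof}
Put $\omega=\log(a/b)$, $F=-f'$, $\mu=\zeta'$ and $P=ab^2e^{-f}$, so that $\Delta_fu=P^{-1}(Pu')'$ for functions of $s$. The tangential soliton equations give
\[
\Delta_f\omega=4(e^{2\omega}-1)/\zeta,\qquad \Delta_f\log\zeta=(8-4e^{2\omega})/\zeta .
\]
The function $\omega$ tends to $-\infty$ as $s\to0$ and to $0$ as $s\to\infty$. Hence $\omega\le0$ by the maximum principle. So $P\omega'$ is nonincreasing, and it is nonnegative because $\omega\to0$. Therefore
\begin{equation}\label{omega}
0\le\omega'\le Ce^f/(ab^2)\qquad\text{for }s\ge1 .
\end{equation}
Integrating the equations for $f$ and $\log\zeta$ from $s=0$ shows that $F>0$ and $\mu>0$. These equations read
\[
F'=1-F^2-\frac{3\mu F}{2\zeta}-\omega'F,\qquad \mu'=8-4e^{2\omega}-F\mu-\frac{\mu^2}{2\zeta}-\omega'\mu .
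\]
The second gives $\mu\le4\sqrt\zeta$. The first then gives $F\to1$, and the second gives $\mu\to4$. By \eqref{omega} and the equation for $\omega$, the function $\omega$ and its derivatives decay exponentially.

Up to these exponentially small terms, the system is polynomial in $F$, $\mu$ and $1/\zeta$. Its linearization in $(F,\mu)$ at $(F,\mu,1/\zeta)=(1,4,0)$ has eigenvalues $-2$ and $-1$. It therefore has a unique formal solution in powers of $1/\zeta$ with this limit, namely $F=1-3/\zeta+\cdots$ and $\mu=4+4/\zeta+\cdots$. The difference between $(F,\mu)$ and the truncation of order $l$ solves an asymptotically stable linear system with forcing $O(\zeta^{-l-1})$. So this difference and its derivatives are $O(\zeta^{-l-1})$. As $l$ is arbitrary, the lemma follows from $m_N=\mu^2/4$, $\na f=-F\mu\,\bd_\zeta$ and $R=1-F^2$.
\end{proof}

The set $D=\{s\le1\}\subset N$ is a disc bundle over $\RR P^2$ with boundary $S$. Its double $Y=D\cup_{\rm id}D$ is an $S^2$-bundle over $\RR P^2$, and $\pi_1(Y)=\ZZ_2$. On the other hand,
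\begin{equation}\label{S4}
D\cup_{\tau^{\pm1}}D\cong S^4 .
\end{equation}
Indeed, $S^3$ acts on this manifold from the left with principal isotropy group $Q_8$. The two singular isotropy groups are the normalizers of two different circles among $\{e^{i\phi}\}$, $\{e^{j\phi}\}$, $\{e^{k\phi}\}$. This is the group diagram of the action by conjugation on the unit sphere of traceless symmetric $3\times3$ matrices.

\subsection{Evolution equations of warped products}\label{sec:warp}

Consider metrics $ds^2+\theta g_S$ on the product of an interval with $S$, where $s$ is arclength. Put
\[
\psi=\sqrt\theta,\qquad y=\psi_s^2,\qquad K=\tfrac12\theta_{ss}=\psi\psi_{ss}+y .
\]
The Ricci flow equation is equivalent to
\begin{equation}\label{RF1}
\bd_t\theta=\theta_{ss}+\frac{\theta_s^2}{2\theta}-4,\qquad [\bd_t,\bd_s]=-3\frac{\psi_{ss}}\psi\,\bd_s .
\end{equation}
Let $\dL=\bd_t-\bd_s^2+(\psi_s/\psi)\bd_s$ and $\Box=\bd_t-\Delta$. Differentiating \eqref{RF1} gives
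\begin{gather}
\dL\theta=4y-4,\qquad \theta\dL K=-4(K-y)^2,\qquad \theta\dL y=4y(1-y)+4y(K-y)-2(K-y)^2,\label{RF2}\\
\Box\,\psi^{-1}=(2-y)\psi^{-3},\qquad \Box(u_s)=(\Box u)_s-3yu_s/\theta\label{RF3}
\end{gather}
for every function $u$ that is constant on the cross-sections.

Where $\theta_s\ne0$ we may use $\theta$ as a coordinate. For any positive function $m(\theta,t)$, set
\begin{equation}\label{gauge}
g=\frac{d\theta^2}{4m}+\theta g_S,\qquad \cT=\bd_t+\Big(2m_\theta+\frac{2m}\theta-4\Big)\bd_\theta .
\end{equation}
Here $y=m/\theta$ and $K=m_\theta$. Writing $L$ for the Lie derivative, one computes
\begin{equation}\label{RF4}
L_{\cT}g+2\Ric=\frac{\mathcal Q(m)-m_t+4m_\theta}{m}\,\frac{d\theta^2}{4m},\qquad
\mathcal Q(m)=4mm_{\theta\theta}-2m_\theta^2-\frac{4mm_\theta}\theta+\frac{2m^2}{\theta^2}.
\end{equation}

\subsection{The Ricci--DeTurck equation}\label{sec:deturck}

Given metrics $g$ and $\hat g$, let $\Xi(g,\hat g)^c=g^{ab}(\Gamma^c_{ab}-\hat\Gamma^c_{ab})$. Suppose that $\bd_t\hat g=-2\Ric(\hat g)+E$. Then $g=\hat g+h$ solves $\bd_tg=-2\Ric(g)+L_{\Xi(g,\hat g)}g$ if and only if
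\begin{equation}\label{RDT}
\bd_th=\Delta_Lh+Q(h)-E,\qquad |Q(h)|\le C\big(|h||\na^2h|+|\na h|^2+|\Rm||h|^2\big)\quad\text{for }|h|\le\tfrac12 .
\end{equation}
Here $Q$ collects the nonlinear terms, $\Delta_Lh=\Delta h+2\Rm(h)-\Ric\circ h-h\circ\Ric$, and all operators are those of $\hat g$.

We use the standard local estimate for this system; see \cite[Proposition 2.5]{Bam} and \cite[Section~4]{LZ}. Suppose that on a parabolic ball of radius $1$ the metric $\hat g$ has bounded geometry, with four derivatives of the curvature bounded. Suppose also that $|h|$, $|\bd_tE|$ and $|\na^jE|$ for $j\le3$ are at most $e$, where $e$ is sufficiently small. Then the parabolic $C^{2,1/2}$ norm of $h$ on the ball of radius $\frac12$ is at most $Ce$. This remains true if the balls are cut off at an initial time at which $h=0$. Higher derivatives are bounded in terms of higher derivatives of $\hat g$ and $E$.

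\section{\bf An open set of neckpinches}\label{sec:neck}

\begin{Def}\label{def:horn}
An end of a Riemannian four-manifold is a \emph{regular horn} if it can be identified with $(0,\theta_*]\times S$ so that the metric is
\[
\frac{d\theta^2}{4A(\theta)}+\theta g_S+k,
\]
where $\ep(\theta):=A(\theta)/\theta$ tends to $0$ as $\theta\to0$, and for $0\le j\le10$,
\[
\ep\ge c\,\theta^{1/100},\qquad \theta^j|A^{(j)}|\le CA,\qquad \theta^{j/2}|\na^jk|\le C\ep^{10}.
\]
\end{Def}

\begin{Pro}\label{prop:neck}
Let $M$ be a closed four-manifold containing $S$ as a two-sided hypersurface. For a nonempty open set of initial metrics, the Ricci flow develops a Type I singularity modeled on the round cylinder $\RR\times S$, and the diameter of the singular region tends to zero. Moreover, $\Omega$ is diffeomorphic to $M\setminus S$ and the two ends of $(\Omega,g(T))$ are regular horns. The identifications of their cross-sections with $S$ are isotopic to the given one.
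\end{Pro}

\begin{proof}
We choose small constants $\eta\gg\kappa\gg\rho$, in this order, and put $\alpha=1/100$.

Fix a smooth function $\Theta$ on $\RR/8\ZZ$ with $\Theta(u)=u^2$ for $|u|\le3$ and $\Theta\ge9$ elsewhere. On $Z=(\RR/8\kappa^{-1/2}\ZZ)\times S$ consider
\[
g_*=dx^2+g_S,\qquad g_\rho=dx^2+\big(\rho^2+\Theta(\sqrt\kappa\,x)\big)g_S,\qquad Z_r=\{\sqrt\kappa\,|x|\le r\}.
\]
Identify $Z_3$ with a collar of $S$ in $M$. Extend $g_\rho|_{Z_3}$ to metrics $G_\rho$ on $M$ that converge smoothly to a metric on $M\setminus S$ as $\rho\to0$. Let $g(t)$, $t\in[0,T)$, be the maximal Ricci flow starting from any metric in a small $C^{50}$ neighborhood of $G_\rho$. We write $o(1)$ for quantities that can be made arbitrarily small, for fixed $\eta$ and $\kappa$, by choosing first $\rho$ and then the neighborhood small. In Steps 1 to 4, constants $C$ are independent of $\eta,\kappa,\rho$.

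By pseudolocality \cite[Theorem 10.3]{Per}, \cite{Lu} and Shi's local estimates, the curvature and its derivatives stay bounded on $M\setminus Z_{1/4}$ for a time independent of $\rho$. Hence $g(t)-G_\rho=o(1)$ in $C^{40}(M\setminus Z_{1/4})$ for $t<\min\{T,\rho^2\}$.

\medskip
\noindent\emph{Step 1: the gauge.}
As in \cite{Sto,LZ}, we transplant the flow to the model. Let $g^\sharp(t)=\chi g(t)+(1-\chi)g_\rho$ on $Z$, where $\chi$ is a fixed cutoff function supported in $Z_3$ and equal to $1$ on $Z_2$. Let $\Phi_t\colon(Z,g^\sharp(t))\to(Z,g_*)$ be the harmonic map heat flow with $\Phi_0={\rm id}$. As long as $\Phi_t$ is a diffeomorphism, $\tilde g=(\Phi_t)_*g^\sharp$ satisfies
\begin{equation}\label{tildeg}
\bd_t\tilde g=\mathcal R(\tilde g):=-2\Ric(\tilde g)+L_{\Xi(\tilde g,g_*)}\tilde g\qquad\text{on }\Phi_t(Z_2).
\end{equation}
The operator $\mathcal R$ depends only on the connection $\na^*$ of $g_*$. This connection is shared by all the metrics $c_1dx^2+c_2g_S$ with constant $c_1,c_2$. After lifting from $S$ to $S^3$, the operator $\mathcal R$ commutes with $SO(4)$. Let $\bar g=ds^2+\theta g_S$ be the $SO(4)$-average of $\tilde g$, and let $h=\tilde g-\bar g$. We use the notation of Section \ref{sec:warp} for $\bar g$, and put $\|h\|_j=\sum_{l\le j}\psi^l|(\na^*)^lh|_{\bar g}$.

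Let $t_*\le\min\{T,\rho^2\}$ be maximal such that on $[0,t_*)$ the map $\Phi_t$ is a diffeomorphism, lies within $\frac1{10}$ of the identity in $C^1(Z\setminus Z_{1/2})$, and
\begin{equation}\label{boot}
|h|+\psi|\na^*\tilde g|+\psi^2|(\na^*)^2\tilde g|<\eta\qquad\text{on }Z .
\end{equation}
Then $t_*>0$. We work on $[0,t_*)$.

By \eqref{boot}, $\tilde g$ varies slowly. Since $\Phi_t$ is an isometry from $g^\sharp$ to $\tilde g$, it follows that $d\Phi_t$ is bounded on the unit neighborhood of $Z\setminus Z_{1/2}$. Local estimates for the harmonic map heat flow give $\Phi_t-{\rm id}=O(t)=o(1)$ in $C^{35}(Z\setminus Z_{1/2})$. Consequently
\begin{equation}\label{outside}
\tilde g-g_\rho=o(1)\quad\text{in }C^{30}(Z\setminus Z_{2/3}).
\end{equation}
On $Z_{3/2}$, \eqref{tildeg} and \eqref{boot} give $\bd_t\tilde g=-4g_S+O(\eta/\theta)$. Parabolic regularity at the scale $\psi$, up to the initial time, then gives
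\begin{equation}\label{basic}
\bd_t\theta=-4+O(\eta),\qquad \theta R(\tilde g)=6+O(\eta),\qquad \|\tilde g\|_{30}\le C\qquad\text{on }Z_{3/2}.
\end{equation}

\medskip
\noindent\emph{Step 2: the asymmetric part decays.}
We claim that, if $\eta$ is small enough,
\begin{equation}\label{asym}
\|h\|_{20}\le o(1)\,\theta^{1/8}\qquad\text{on }Z_1 .
\end{equation}
Fix $t'<t_*$, and let $\Lambda$ be the maximum of $\theta^{-1/8}|h|$ on $Z_{3/2}\times[0,t']$. Let $\Lambda_0$ be the supremum of $\theta^{-1/8}\|h\|_{25}$ over the part of this set where $t=0$ or $\sqrt\kappa|x|>\frac23$. Then $\Lambda_0=o(1)$.

For $\gamma\in SO(4)$, the tensor $\tilde g-\gamma^*\tilde g$ is a difference of two solutions of \eqref{tildeg}. So it solves a linear parabolic system whose coefficients are controlled by \eqref{basic}. Its average over $\gamma$ is $h$. Schauder estimates therefore give $\|h\|_{20}\le C(\Lambda+\Lambda_0)\theta^{1/8}$ on $Z_1$, and it suffices to prove $\Lambda\le C\Lambda_0$.

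If this fails, there is a sequence of examples with $\eta\to0$, $\kappa\to0$ and $\Lambda/\Lambda_0\to\infty$. The point at which $\Lambda$ is attained lies in $Z_{2/3}$. Move it to $x=0$, $t=0$, rescale parabolically so that $\theta=1$ there, and rescale $x$ so that $|dx|=1$ there. By \eqref{boot}, \eqref{outside} and \eqref{basic}, the metrics converge to the shrinking cylinder $dx^2+\theta g_S$, $\theta=1-4t$, on $\RR\times S$. Normalize $h$ to have norm $1$ at the base point. A subsequence converges to a nonzero solution of the linearization of \eqref{tildeg}, which is $\bd_th=\Delta_Lh$. The limit has $SO(4)$-average zero and satisfies $|h|\le\theta^{1/8}$. If the rescaled initial times stay bounded, it vanishes at the initial time and we extend it by zero. So we may assume that it is ancient.

Split $h$ into its $dx^2$ component, its mixed component, and the pure trace and traceless parts $h^{\rm tr}$ and $h^\circ$ of its tangential component. This splitting is parallel, and
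\begin{equation}\label{cylRm}
2\Rm(h,h)=\big(4|h^{\rm tr}|^2-2|h^\circ|^2\big)/\theta .
\end{equation}
The two scalar components have mean zero on each cross-section. The first nonzero eigenvalue of $S$ is at least $8$, because the linear functions on $S^3$ are not invariant under $-1\in Q_8$. On one-forms, $\int|\na\beta|^2\ge\int|\beta|^2$, because the Hodge Laplacian of $S^3$ on one-forms is at least $3$ and $\Ric=2$. Hence $I(x,t)=\int_S|h|^2\,dV_{g_S}$ satisfies
\[
(\bd_t-\bd_x^2)I\le-2I/\theta .
\]
By the maximum principle, $\sup_x\theta^{-1/2}I$ is nonincreasing in $t$. It is at most $C\theta^{-1/4}$, which tends to $0$ as $t\to-\infty$. Thus $h=0$, a contradiction. This proves \eqref{asym} and fixes $\eta$.

\medskip
\noindent\emph{Step 3: the profile.}
Average \eqref{tildeg} and use \eqref{asym}. In this step $\bd_t$ denotes differentiation along $\bd_t-\Xi(\bar g,g_*)$. With this convention $\Box x=0$. Moreover, $\bar g$ satisfies \eqref{RF1}--\eqref{RF3} on $Z_1$ up to errors whose scale-invariant $C^{15}$ norm is $o(1)\theta^{1/8}$.

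Set
\[
G=K+y,\qquad B=K+2y,\qquad W_j=\theta\,(B/\theta)^{j/2},\qquad \xi=(\log x_s)_s .
\]
We claim that on $Z_1$,
\begin{equation}\label{profile}
G>\tfrac\kappa2\theta^\alpha,\qquad K+\kappa\theta^\alpha<3\kappa,\qquad |\bd_s^j\theta|<W_j\quad(3\le j\le12),\qquad |\xi|<\sqrt\kappa/\psi .
\end{equation}
For $g_\rho$ we have $\theta=\rho^2+\kappa x^2$, $K=\kappa$ and $x=s$. So \eqref{profile} holds at $t=0$, and by \eqref{outside} it holds on $\bd Z_1$. Suppose that equality occurs for the first time, necessarily at an interior point.

Up to that time $(\psi^3)_{ss}=3\psi G>0$. So $\theta$ has a single critical point in $Z_1$, where it takes its minimum $\theta_{\min}$. On either side of this point, $(\theta y)_\theta=K$ and $(\theta^2y)_\theta=\theta G$. Integrating, we get
\begin{equation}\label{ybounds}
\tfrac\kappa5\theta^\alpha(1-\theta_{\min}/\theta)\le y\le3\kappa .
\end{equation}
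Since $K>-y$, we have $\max\{|K|,y,G\}\le B\le9\kappa$. Together with the bound for $\bd_s^3\theta$, this gives
\begin{equation}\label{slow}
|(\log\theta)_s|+|(\log B)_s|\le C\sqrt{B/\theta}.
\end{equation}
All error terms have scale-invariant size $o(1)\theta^{1/8}\le o(1)G^6$. They are absorbed by the strict inequalities below, so we omit them.

By \eqref{RF2} we have $\theta\dL\theta^\alpha\le-3\alpha\theta^\alpha$ and
\[
\theta\dL G=4y(1-9y)+28Gy-6G^2\ge-6G^2 .
\]
Thus $\theta\dL(K+\kappa\theta^\alpha)\le-3\alpha\kappa\theta^\alpha<0$. Where $G=\frac\kappa2\theta^\alpha$, we have $\theta\dL(G-\frac\kappa2\theta^\alpha)\ge G(3\alpha-6G)>0$. This excludes equality in the first two inequalities of \eqref{profile}.

Suppose that $|\bd_s^j\theta|=W_j$ at the point. Then $|\bd_s^{j+1}\theta|=|\bd_sW_j|$ there, so by \eqref{slow} we have $|\bd_s^l\theta|\le CW_l$ for $1\le l\le j+1$. By \eqref{RF1} and induction, $(\bd_t-\bd_s^2)\bd_s^j\theta$ is a linear combination of terms $\theta\prod_p(\bd_s^{l_p}\theta/\theta)$ with $1\le l_p\le j+1$ and $\sum l_p=j+2$. Hence
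\[
|(\bd_t-\bd_s^2)\bd_s^j\theta|\le CW_{j+2}\le C\kappa W_j/\theta .
\]
On the other hand, \eqref{RF2} gives $\theta\dL B\ge-CB^2$. With \eqref{slow} this yields
\[
(\bd_t-\bd_s^2)W_j\ge(2j-4-C\kappa)W_j/\theta .
\]
Since $j\ge3$, these inequalities are incompatible with a first contact.

Finally, \eqref{RF3} and $\Box x=0$ give $\Box\xi=2\xi\xi_s-3(y/\theta)_s-3y\xi/\theta$. At a first contact with $\pm\sqrt\kappa/\psi$ this is $O(\kappa^{3/2}\psi^{-3})$, whereas $\Box(\sqrt\kappa/\psi)\ge\sqrt\kappa\,\psi^{-3}$. This is again impossible, and \eqref{profile} follows.

\medskip
\noindent\emph{Step 4: closing the argument.}
By \eqref{asym}, \eqref{profile} and \eqref{ybounds}, we have $|h|+\psi|\na^*\tilde g|\le C\sqrt\kappa$ on $Z_1$. By \eqref{outside} the same holds on the rest of $Z$. Interpolating with the bounds for third derivatives, we see that the left side of \eqref{boot} is at most $C\kappa^{1/4}<\eta/2$. The condition on $\Phi_t$ was improved in Step 1.

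If $t_*<\min\{T,\rho^2\}$, then $\theta$ is bounded below on $[0,t_*)$ by \eqref{basic}. So $\tilde g$ stays uniformly equivalent to $g_*$, and $\Phi_t$ extends past $t_*$ as a diffeomorphism. This contradicts the maximality of $t_*$. Since $\theta_{\min}$ starts near $\rho^2$ and decreases at a rate of at least $3$, we conclude that $t_*=T<\rho^2$. The curvature is comparable to $1/\theta$ on the neck and is bounded elsewhere. Hence $\theta_{\min}\to0$ as $t\nearrow T$. As $\theta\ge3(T-t)$, the singularity is of Type I.

\medskip
\noindent\emph{Step 5: the singular time.}
By \eqref{basic}, $\theta$ converges uniformly on $Z_1$ to a function $\theta_T$, and $\tilde g$ converges smoothly on $\{\theta_T>0\}$. The sublevel sets of $\theta$ are intervals in $x$, so $\{\theta_T=0\}$ is an interval, possibly a point. By \eqref{ybounds}, the length of $\{\theta\le r^2\}$ is $O(r^{1-\alpha})$, uniformly in $t$. So the diameter of the singular region tends to zero.

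The curves $t\mapsto\Phi_t(p)$ have speed $|\Xi|\le C\eta/\psi$, so $\theta$ has derivative $-4+O(\eta)$ along them too. Along each of them, either $\theta\to0$ and the curvature blows up, or the curve converges to a point of $\{\theta_T>0\}$, where $\Xi$ is smooth up to time $T$. Thus $\Phi_t$ converges to an isometry from the two ends of $(\Omega,g(T))$ onto the two components of $(Z_1\cap\{\theta_T>0\},\tilde g(T))$. Near $\bd Z_1$ this isometry is close to the identity. This proves the topological assertions.

Next, we show that $K_\infty:=\limsup_{\theta\to0}K\le0$, where the limit is taken in $Z_1\times[0,T)$. Suppose that $K_\infty>0$. Rescale to $\theta=1$ at a sequence of points realizing $K_\infty$. The error terms tend to zero, so we get a warped product Ricci flow. It is defined near the base point for $t\le0$, and it is complete for $t<0$ because $\theta\ge3|t|$. In it, $K$ attains its maximum $K_\infty$ at the base point. The strong maximum principle and \eqref{RF2} give $K\equiv y\equiv K_\infty$ for $t<0$. Then $\psi$ is a positive nonconstant linear function on $\RR$, which is absurd.

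Since $(\theta y)_\theta=K$ and $K>-y$, it follows that $y\to0$ and $K\to0$ as $\theta\to0$. With \eqref{asym}, this shows that the singularity is modeled on the round cylinder.

At time $T$, on either end, put $A=\theta y=\theta_s^2/4$ and $k=h$, so that $\ep=y$. Then \eqref{ybounds} gives $\ep\ge c\theta^\alpha$, and \eqref{asym} gives the bounds for $k$. It remains to prove that $y\ge cB$. Indeed, the bounds for $A^{(j)}$ then follow from \eqref{profile} and $\theta\bd_\theta=(\theta/\theta_s)\bd_s$.

Consider a point with values $\psi_0,y_0,B_0$, where $y_0\le B_0/100$. By \eqref{slow}, $\psi$ and $B$ change by at most a factor of $2$ on an interval of length $c\psi_0/\sqrt{B_0}$ that starts at this point and runs towards the tip. Since $\theta^2y$ is monotone, we have $y\le16y_0$ on this interval, and so $G=B-y\ge B_0/4$. Integrating $(\psi^3)_{ss}=3\psi G$ over it gives $\psi_0^2\sqrt{y_0}\ge c'\psi_0^2\sqrt{B_0}$, as required.
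\end{proof}

\section{\bf Construction of approximate continuations}\label{sec:approx}

From now on the singular time is $t=0$. Let $(\Omega,g_0)$ be the union of a compact set and finitely many regular horns. For each horn, choose an isometry between its cross-section $S$ and the cross-section $S$ of the end of $N$. Let $X$ be the closed manifold obtained by truncating the horns and attaching copies of $D$ by these isometries. We describe the construction on one horn, taking $\theta_*$ and then $t_1$ small.

Put
\[
\sigma=\theta+4t,\qquad \lambda(t)=\tfrac14A(4t)=t\,\ep(4t).
\]
Glue $\{\theta>\zeta_0\lambda(t)\}\subset\Omega\times[0,t_1]$ to $\{\lambda(t)\zeta<\theta_*\}\subset N\times(0,t_1]$ by the relation $\theta=\lambda(t)\zeta$ and the chosen isometry. Here $\zeta_0$ is a fixed large number, and the first set includes the compact part of $\Omega$. The result is a spacetime $\mathcal X$ whose slice at $t=0$ is $\Omega$ and whose slices at $t>0$ are diffeomorphic to $X$. The function $\theta$ extends over the cap as $\lambda\zeta$.

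In what follows, $A$, its derivatives and $\ep$ are evaluated at $\sigma$ unless another argument is shown. Define
\begin{equation}\label{weight}
z=\frac A\theta=\frac{\ep\sigma}\theta,\qquad w=\ep^{1/10}z^{11/10}.
\end{equation}
By Definition \ref{def:horn}, $A$ changes by a bounded factor when its argument does. Hence, where $\theta\le t$, the function $\ep$ is comparable to $\ep(4t)$ and $z$ is comparable to $1/\zeta$. Where $\theta\ge t$, we have $\ep\le z\le5\ep$. In particular $w\le C\ep^{1/10}$. We extend $\theta$ and $w$ to the rest of $\mathcal X$ as smooth positive functions. The $O(\cdot)$ estimates below persist after applying $\theta\bd_\theta$ or $\theta\bd_t$, at least three times.

\begin{Pro}\label{prop:approx}
There are a smooth metric $\hat g$ on the slices of $\mathcal X$, equal to $g_0$ at $t=0$, and a vector field $\cT$ with $\cT t=1$, with the following properties.
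\begin{enumerate}
\item Where $\zeta\le\ep(4t)^{-2/5}$, we have $\hat g=\lambda g_N$ and $\cT=\bd_t+\lambda^{-1}\na f$ on $N\times(0,t_1]$.
\item At the scale $\sqrt\theta$, the metric $\hat g$ has bounded geometry, with four derivatives of the curvature bounded. On parabolic balls of radius $c\sqrt\theta$, defined using $\cT$, the functions $\theta$ and $w$ vary by bounded factors.
\item The error $E=L_{\cT}\hat g+2\Ric(\hat g)$ is smooth, and on $\{\theta\le\theta_*/2\}$ it satisfies
\begin{equation}\label{error}
\sum_{j=0}^3\theta^{1+j/2}|\na^jE|+\theta^2|L_{\cT}E|\le C\ep^{1/20}w .
\end{equation}
\end{enumerate}
\end{Pro}

\begin{proof}
Write $\zeta_1=\ep(4t)^{-2/5}$.

\emph{The inner region $\zeta\le2\zeta_1$.} Define $g_{\rm in}$ and $\cT_{\rm in}$ by the formulas in (1). The soliton equation gives $E=(\lambda'/\lambda)g_{\rm in}$. Since $|\lambda'/\lambda|\le C/t$,
\begin{equation}\label{inner}
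\theta|E|\le C\theta/t\le C\ep\zeta\le C\ep^{3/5},\qquad\text{while}\qquad w\ge c\,\ep^{1/10}\zeta_1^{-11/10}\ge c\,\ep^{27/50}.
\end{equation}
As $\frac35-\frac{27}{50}>\frac1{20}$, this gives \eqref{error} for $g_{\rm in}$.

\emph{The outer region $\zeta\ge\zeta_1$.} Here $z\le C\ep^{2/5}$. Let $m=A+m_1$, where
\[
m_1=\big(AA''-\tfrac12A'^2\big)(\sigma-\theta)-AA'\log\frac\sigma\theta+\frac{A^2}2\Big(\frac1\theta-\frac1\sigma\Big).
\]
Then $m_1=0$ at $t=0$. Since $(\bd_t-4\bd_\theta)\sigma=0$, we have $(\bd_t-4\bd_\theta)m=\mathcal Q(A)$, with $\mathcal Q$ as in \eqref{RF4}. Also
\begin{equation}\label{m1}
\frac{m_1}A=\frac z2+O\Big(\ep+\ep\log\frac\sigma\theta\Big)=O(z).
\end{equation}
Hence $\mathcal Q(m)-\mathcal Q(A)=O(A^2z/\theta^2)=O(Az^2/\theta)$. By \eqref{RF4}, the metric and the vector field $\cT_{\rm out}$ given by \eqref{gauge} have error $\theta|E|=O(z^2)$.

Let $g_{\rm out}$ be this metric plus $\chi(\theta/t)k$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty]$. Then $g_{\rm out}=g_0$ at $t=0$. On the support of the new term, $\theta$ is comparable to $\sigma$. There the spatial part of $\cT_{\rm out}$ has length $O((\ep\theta)^{-1/2})$ and covariant derivative $O(1/\theta)$. So each application of $\theta L_{\cT_{\rm out}}$ to $k$ costs a factor $O(\ep^{-1/2})$, and the new term contributes $O(\ep^9)$ to the left side of \eqref{error}. Since $\ep\le z$ and
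\[
z^2/w=z^{9/10}\ep^{-1/10}\le C\ep^{13/50},
\]
the estimate \eqref{error} holds for $g_{\rm out}$.

\emph{The overlap $\zeta_1\le\zeta\le2\zeta_1$.} Here $\theta/t=O(\ep^{3/5})$ and $\zeta^{-2}=O(\ep^{4/5})$. By Lemma \ref{lem:asymp}, up to exponentially small terms, $g_{\rm in}$ has the form \eqref{gauge} with $m$ replaced by
\[
\lambda m_N(\theta/\lambda)=A(4t)\Big(1+\frac{A(4t)}{2\theta}+O(\zeta^{-2})\Big).
\]
Comparing with \eqref{m1}, we obtain $|g_{\rm in}-g_{\rm out}|=O(\ep^{3/5})$. Similarly,
\[
\cT_{\rm in}\theta=-4+\frac8\zeta+O\Big(\zeta^{-2}+\frac\theta t\Big),\qquad \cT_{\rm out}\theta=-4+2z+O(\ep+z^2).
\]
Since $z=4\zeta^{-1}(1+O(\theta/t))$, it follows that $\cT_{\rm in}-\cT_{\rm out}=O(\ep^{3/5})\bd_\theta$.

Interpolate between the two metrics, and between the two vector fields, with a cutoff function of $\zeta/\zeta_1$. For a function $u(\theta,t)$ we have $|L_{u\bd_\theta}g_{\rm out}|\le C(|u|/\theta+|u_\theta|)$. So the interpolation changes $\theta E$ by $O(\ep^{3/5})$, which is admissible by \eqref{inner}.

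Finally, interpolate between $(g_{\rm out},\cT_{\rm out})$ and $(g_0,\bd_t)$ on $\{\theta_*/2\le\theta\le\theta_*\}$. Property (2) follows from the formulas above, Lemma \ref{lem:asymp}, and the bounds $|\cT\theta|\le C$ and $|\na\theta|\le C\sqrt\theta$.
\end{proof}

\section{\bf Barrier functions and a Liouville theorem}\label{sec:barrier}

On the part of $\mathcal X$ that looks like a neck, the weight $w$ is a strict barrier.

\begin{Lem}\label{lem:barrier}
Along any sequence of points of $\mathcal X$ with $t\to0$, $\theta\to0$ and $\theta/\lambda\to\infty$, we have
\[
(\cT-\Delta)w=\Big(\frac{22}5+o(1)\Big)\frac w\theta,\qquad 2\Rm(h,h)\le\big(4+o(1)\big)\frac{|h|^2}\theta\quad\text{for all }h .
\]
\end{Lem}

\begin{proof}
Along such a sequence $z\to0$. By the construction of $\hat g$ and Lemma \ref{lem:asymp}, the tensor $\theta\Rm$ converges to the curvature of the unit cylinder. So the second statement follows from \eqref{cylRm}. For the same reason,
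\[
\cT\theta=-4+o(1),\qquad \cT\sigma=o(1),\qquad |\na\theta|^2=o(\theta),\qquad \Delta\theta=o(1).
\]
Now $w=e(\sigma)\theta^{-11/10}$ with $\sigma|e'|+\sigma^2|e''|\le Ce$, and $\sigma\ge\theta$. The first statement follows.
\end{proof}

On the cap we use the stability of the soliton instead. The decay assumed in the next statement excludes the stationary solution $h=\Ric$, whose norm is comparable to $\zeta^{-1}$.

\begin{Pro}\label{prop:liouville}
Let $h$ solve $\bd_th=\Delta_fh+2\Rm(h)$ on $N\times(-\infty,0]$, with $|h|\le C\zeta^{-11/10}$. Then $h=0$.
\end{Pro}

\begin{proof}
We may assume that $|h|\le\zeta^{-11/10}$. We first show that $h$ decays exponentially.

Let $q=41/(10\zeta)$. By Lemma \ref{lem:asymp} and \eqref{cylRm}, if $\ell\ge1$ is large, then $\bd_t|h|\le(\Delta_f+q)|h|$ at points of $\{\zeta\ge\ell\}$ where $h\ne0$. Also $\Delta_f\zeta\to4$ and $|\na\zeta|^2=O(1)$ at infinity, and $\Delta_fe^{3f/4}=(-\frac34+\frac9{16}|\na f|^2)e^{3f/4}$. After increasing $\ell$, we therefore have
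\[
(\Delta_f+q)\zeta^{-21/20}\le-\frac{\zeta^{-21/20}}{20\zeta},\qquad (\Delta_f+q)e^{3f/4}\le0\qquad\text{on }\{\zeta\ge\ell\}.
\]
Choose $C_0$ so that $C_0e^{3f/4}\ge\zeta^{-11/10}$ on $\{\zeta\le\ell\}$. For $\ell'>\ell$ and $t'<0$, the maximum principle on $\{\ell\le\zeta\le\ell'\}\times[t',0]$ gives
\[
|h|\le C_0e^{3f/4}+\Big((\ell')^{-1/20}+e^{-(t-t')/(20\ell')}\Big)\zeta^{-21/20}.
\]
Letting $t'\to-\infty$ and then $\ell'\to\infty$, we get $|h|\le C_0e^{3f/4}$. Interior estimates give the same decay for the derivatives of $h$. In particular, $h(t)$ is uniformly bounded in $H^2(e^{-f}dV)$.

Under the substitution $h=e^{f/2}u$, the quadratic form in \eqref{stable} becomes
\[
\int\Big(|\na u|^2+\frac{1+R}4|u|^2-2\Rm(u,u)\Big)dV .
\]
The curvature tends to zero at infinity, so the essential spectrum lies in $[\frac14,\infty)$. Hence the bottom $\nu$ of the spectrum is either at least $\frac14$ or an eigenvalue. In both cases $\nu>0$, by \eqref{stable}. Therefore
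\[
\frac d{dt}\int|h|^2e^{-f}dV\le-2\nu\int|h|^2e^{-f}dV .
\]
Since the integral is bounded on $(-\infty,0]$, it vanishes.
\end{proof}

\section{\bf Flowing out of the singularity}\label{sec:proof}

We now correct the approximate flow to an exact one.

\begin{Thm}\label{thm:forward}
Let $(\Omega,g_0)$ and $X$ be as in Section \ref{sec:approx}. There is a smooth Ricci flow on $X$, defined for small $t>0$, that satisfies (1)--(3) of Definition \ref{def:cont} with $T=0$ and $g(T)=g_0$.
\end{Thm}

\begin{proof}
Use the flow of $\cT$ to identify the slices of $\mathcal X$ at positive times. For $t_0>0$, let $h$ be the maximal solution of \eqref{RDT} with $h(t_0)=0$. Fix $\eta>0$ so small that $\eta w$ is below the threshold of the local estimate in Section \ref{sec:deturck}. We apply that estimate at the scale $c\sqrt\theta$, with $c$ small. By Proposition \ref{prop:approx}, as long as $|h|\le\eta w$ we have
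\begin{equation}\label{schauder}
\sqrt\theta\,|\na h|+\theta|\na^2h|+\theta|L_{\cT}h|\le Cw,
\end{equation}
together with the corresponding H\"older bounds. In particular, $\theta|Q(h)|\le Cw^2$, and the solution continues to exist as long as $|h|\le\eta w$.

We claim that, after decreasing $t_1$, we have $|h|<\eta w$ on $[t_0,t_1]$ for every $t_0\in(0,t_1)$. Otherwise there are solutions $h_i$, starting at times $t_{0,i}$, for which equality holds for the first time at points $(p_i,t_i)$ with $t_i\to0$. After passing to a subsequence, one of three cases occurs.

\emph{Case 1: $\theta(p_i,t_i)$ is bounded below.} Then $w(p_i,t_i)$ is bounded below. But \eqref{schauder} gives $|h_i|(p_i,t_i)\le Ct_i\to0$, a contradiction.

\emph{Case 2: $\theta\to0$ and $\theta/\lambda\to\infty$ at $(p_i,t_i)$.} At a first contact, $(\cT-\Delta)(|h_i|-\eta w)\ge0$. On the other hand, \eqref{RDT} and Kato's inequality give
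\[
(\cT-\Delta)|h_i|\le\frac{2\Rm(h_i,h_i)}{|h_i|}+|Q(h_i)|+C|E| .
\]
At $(p_i,t_i)$ we have $\ep\to0$ and $w\to0$. By \eqref{error} and \eqref{schauder}, the last two terms are therefore $o(w/\theta)$. Lemma \ref{lem:barrier} now gives $\frac{22}5\eta\le4\eta+o(1)$, a contradiction.

\emph{Case 3: $\theta/\lambda$ is bounded at $(p_i,t_i)$.} Then the points $p_i$ lie in a compact subset of $N$. Work in the coordinates $N\times(0,t_1]$, move $t_i$ to $0$, and rescale the metric and time by $\lambda(t_i)^{-1}$. Since $|\lambda'|\le C\ep(4t)\to0$, the background converges to $g_N$ and the vector field $\cT$ converges to $\bd_t+\na f$. Also $w/w(p_i,t_i)$ converges to a constant multiple of $\zeta^{-11/10}$.

By \eqref{schauder}, a subsequence of $h_i/w(p_i,t_i)$ converges locally to a nonzero tensor $h_\infty$ with $|h_\infty|\le C\zeta^{-11/10}$. The terms $Q$ and $E$ disappear in the limit, as in Case 2. Thus
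\[
\bd_th_\infty=\Delta_Lh_\infty-L_{\na f}h_\infty=\Delta_fh_\infty+2\Rm(h_\infty).
\]
If the rescaled initial times stay bounded, $h_\infty$ vanishes at the limiting initial time and we extend it by zero. In either case we contradict Proposition \ref{prop:liouville}. This proves the claim.

Now let $t_0\to0$. The background is smooth on $\mathcal X$, including the slice $t=0$. So the local estimates bound all derivatives of $h$ on compact subsets of $\mathcal X$, up to the initial time $t_0$ and uniformly in $t_0$. A subsequence converges to a smooth solution $h$ on $\mathcal X$ that vanishes at $t=0$ and satisfies $|h|\le\eta w$ and \eqref{schauder}.

The metric $g^+=\hat g+h$ and the vector field $\cT^+=\cT-\Xi(g^+,\hat g)$ satisfy $L_{\cT^+}g^+=-2\Ric(g^+)$. The slices at positive times are closed, so the flow of $\cT^+$ turns $g^+$ into a Ricci flow on $X$. The integral curves starting at $t=0$ define an open embedding $\Omega\subset X$ for which (1) of Definition \ref{def:cont} holds.

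For (2), let $\Omega'=\Omega\setminus\{\theta<r^2\}$ with $r$ small. For small $t$, the set $X\setminus\Omega'$ lies in $\{\theta<2r^2\}$. There $w\le C\ep^{1/10}$ is small, so $g^+$ is close to $\hat g$ in $C^2$ at the scale $\sqrt\theta$. By Lemma \ref{lem:asymp} and the construction of $\hat g$, this gives $R(g^+)\ge c/\theta\ge c/(2r^2)$. Each component has diameter at most
\[
Cr+C\int_0^{2r^2}\frac{d\theta}{\sqrt{A(\theta+4t)}}\le Cr^{99/100},
\]
because $A(\sigma)\ge c\sigma^{101/100}$. Its volume is at most $Cr^3$ times this number. This proves (2).

Finally, $|\Rm|\ge c/\theta$ wherever $\theta$ is small. So a ball of radius $r\le1$ on which $|\Rm|\le r^{-2}$ has $r\le C\sqrt\theta$ at its center. Since the geometry is bounded at the scale $\sqrt\theta$, the ball has volume at least $cr^4$. This proves (3).
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
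By \eqref{S4}, $S^4=D\cup_\tau D'$, where $D'$ is a second copy of $D$. Write $M=M\#S^4$, with the connected sum taken in the interior of $D'$. Then $S=\bd D$ is a two-sided hypersurface that separates $M$ into $D$ and $M\#D'$. Let $\mathcal O$ be the open set given by Proposition \ref{prop:neck}.

For any initial metric in $\mathcal O$, the manifold $(\Omega,g(T))$ has two components, diffeomorphic to the interiors of $D$ and $M\#D'$. Each has one end, which is a regular horn. Apply Theorem \ref{thm:forward}, choosing a power of $\tau$ on each horn independently. By \eqref{S4} and the definition of $Y$, attaching a cap to $D$ gives $Y$ for one of the three choices and $S^4$ for the other two. In the same way, attaching a cap to $M\#D'$ gives $M\#Y$ or $M$. So all four manifolds in the statement carry smooth continuations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $d=\dim H_1(M;\ZZ_2)$. Since $\pi_1(Y)=\ZZ_2$, the first $\ZZ_2$-Betti numbers of $M\sqcup S^4$, $M\sqcup Y$ and $(M\#Y)\sqcup Y$ are $d$, $d+1$ and $d+2$. Thus every metric in the nonempty open set $\mathcal O$ has smooth continuations of three different homotopy types.
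\end{proof}

\end{document}
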